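\documentclass[11pt]{article}
\usepackage{amssymb, amsthm, amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}\newtheorem{df}[thm]{Definition}
\theoremstyle{definition}\newtheorem{exm}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cW}{\mathcal{W}}

\title{Minimal diffeomorphisms on closed three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every closed connected three-manifold admits a minimal
diffeomorphism of class $C^\infty$, and that such diffeomorphisms
accumulate on the identity. When the manifold is orientable, every
orientation preserving diffeomorphism of finite order is shown to be
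a $C^\infty$ limit of minimal diffeomorphisms. In particular, every
orientation preserving diffeomorphism of a closed orientable hyperbolic
three-manifold is isotopic to a minimal one.
\end{abstract}

\section{Introduction}

A classical theorem of Fathi and Herman \cite{FH} says that a closed
connected manifold with a locally free circle action carries a minimal
$C^\infty$ diffeomorphism, that is, one all of whose orbits are dense.
Minimal diffeomorphisms are an important source of simple $C^*$-algebras
(see \cite{TW}), and the lack of a dynamical description of isomorphism
for these algebras was a motivation for the work of Lin and Matui
\cite{LM} on approximate conjugacy. A more basic problem, going back at
least to Gottschalk \cite{Go}, is to decide which spaces carry a minimal
system at all; see \cite{DPS} for a recent account. On a closed manifold
the Euler characteristic is an obstruction, by a theorem of Fuller
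\cite{Fu}. In dimension three this obstruction always vanishes, whereas
the theorem of Fathi and Herman applies only to Seifert manifolds. The
strong stable foliations of mixing Anosov flows \cite{Pl} give minimal
homeomorphisms on some other three-manifolds, but these foliations are
in general not smooth. We know of no earlier example of a minimal
$C^\infty$ diffeomorphism on a closed hyperbolic three-manifold.

In this paper we show that there is no obstruction in dimension three.
Every closed connected three-manifold, orientable or not, has minimal
$C^\infty$ diffeomorphisms arbitrarily close to the identity. The
identity may be replaced by any diffeomorphism of finite order which
generates a free action or preserves an orientation
(Theorem \ref{main}). For an orientable hyperbolic manifold this covers
all orientation preserving isotopy classes. We make no claim about
unique ergodicity or about the existence of an invariant volume form.

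The framework is the approximation by conjugation method of Anosov and
Katok \cite{AK,FK}, in the Baire category form used in \cite{FH}. The
difficulty is to find a substitute for the circle action. We start with
a flow transverse to the pages of an open book and stop it on finitely
many annuli which issue from the binding. Every orbit then converges to
a region where a circle does act. Along the free edges of the annuli we
use the mirror symmetry of Wilson's plug \cite{Wi}. The main task is to
carry all the recurrent orbits through a prescribed open set, by a
conjugation which changes the system very little. This is reduced to
three local moves and to a combinatorial property of the annuli.

One of the moves rests on the fact that a large holonomy can be produced
by a small perturbation acting for a long time. This idea, and the use of
a closed Lie algebra to implement it, are close to the work of Berger,
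Gourmelon and Helfter \cite{BGH}. The combinatorial property is a relative
of Li's condition that a branched surface have no sink discs \cite{Li}.
Building such objects from fibers and arcs is familiar from the work of
Roberts \cite{Ro}, and the surgery on arcs is the usual one (see
\cite{Ha}). We prove the versions we need.

The plan of the paper is the following.
In Section 2, we fix notation and describe the mapping torus on which
we work.
In Section 3, the annuli are constructed.
Section 4 introduces a class of model vector fields.
In Section 5, we move wandering orbits of the models, and in Section 6
we move their invariant tori.
The main theorem is proved in Section 7.
Section 8 contains examples.

\section{Preliminaries}

Manifolds, maps and vector fields are of class $C^\infty$, and limits
of maps and vector fields are taken in the $C^\infty$ topology. We write
$\lVert\cdot\rVert_k$ for a $C^k$ norm and put $\T^n=\R^n/\Z^n$. A vector
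$\beta\in\R^2$ is identified with the vector field it generates on a
manifold with a $\T^2$-action, and $R_\beta$ denotes the time-one map of
this field. We call $\beta$ rational if it is a nonzero multiple of a
nonzero integer vector.

Let $X$ be a vector field on a closed manifold and let $U$ be an open
set. The union of the orbits of $X$ which meet $U$ is an open set,
denoted by $U_X$. If a compact set is contained in $U_X$, then it is
contained in $U_{X'}$ for all $X'$ near $X$. For a diffeomorphism
$\sigma$ and a positive function $c$, we have
\begin{equation}\label{sat}
U_{c\sigma_*X}=\sigma\bigl((\sigma^{-1}U)_X\bigr).
\end{equation}

A function is flat on a set if it vanishes there together with all its
derivatives. Taylor's formula gives the following.

\begin{lem}\label{flat}
Let $a$ be flat on a compact set $E$. Suppose that $\kappa_\delta$ is
supported within distance $O(\delta)$ of $E$ and that
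$\lVert\kappa_\delta\rVert_k=O(\delta^{-k})$ for every $k$. Then
$\kappa_\delta a\to0$ as $\delta\to0$.
\end{lem}
\bigskip

From here to the end of Section 7, $M$ is a closed connected
three-manifold and $f$ is a diffeomorphism of $M$ of finite order. We
assume either that the group $\langle f\rangle$ acts freely, which
includes the case $f=\id$, or that $M$ is orientable and $f$ preserves
orientation. Let
\[ W=(M\times\R)/\bigl((x,s+1)\sim(f(x),s)\bigr),\qquad Y=\partial_s. \]
The field $Y$ generates a circle action on $W$ whose orbit space is
$N=M/\langle f\rangle$. The isotropy groups in $M$ are cyclic groups of
rotations. Hence $N$ is a closed three-manifold, and $W\to N$ is a
principal circle bundle outside a link $L\subset N$, possibly empty.
When $f=\id$, we simply have $W=M\times S^1$ and $N=M$.

Let $K$ be a component of $L$, or a knot in $N\setminus L$ with orientable
neighborhood. Its preimage in $M$ has an invariant tubular neighborhood,
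each component of which can be identified with $S^1\times D^2$ so that
its stabilizer rotates the two factors. (The core cannot be reversed,
since the isotropy groups along it are trivial or consist of rotations
about it.) The part of $W$ over this neighborhood of $K$ is therefore a
copy of $\T^2\times D^2$, and the circle generated by $Y$ is a subgroup of
the standard $\T^3$ acting there. The quotient of $\T^3$ by this circle
gives linear structures on the concentric tori around $K$.

\begin{lem}\label{link}
There is a link in $N$ containing $L$, with at least three components and
with orientable neighborhood, whose exterior $N_0$ fibers over the circle.
The fiber is connected, and the fibration has nonzero degree on the
meridian of each component.
\end{lem}
\begin{proof}
Every closed three-manifold has an open book decomposition; see \cite{Al}
for the orientable case and \cite{BE} for the nonorientable case. If $L$
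is not empty, then $N$ is orientable, and we may take the pages transverse
to $L$. Indeed, $N$ is a covering of $S^3$ branched over a link \cite{Hi}.
By general position, $L$ is embedded by the covering map in the complement
of the branch link. By \cite{Al}, the union of these two links in $S^3$
is a closed braid about some axis, and we pull back the open book of this
axis.

Let $L_1$ be the union of $L$ and a small meridian of the binding. Attach
to each component of $L_1$ a thin two-sided annulus whose other boundary
circle is also transverse to the pages. These other circles form a link
$L_2$. Let $N_0$ be the exterior of the union of $L_1$, $L_2$ and the
binding. The page angle $\varphi:N_0\to\R/\Z$ is a submersion on $N_0$ and
on $\partial N_0$. Let $\xi$ be a closed one-form dual to the annuli. For
a large integer $m$, the form $m\,d\varphi+\xi$ is nonsingular on $N_0$
and on $\partial N_0$. Its periods are integers, and on the meridians they
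are $\pm1$ or $\pm m$. Divided by the generator of its group of periods,
it defines the required fibration.
\end{proof}

From now on $K$ denotes a component of this link. Choose a radial
coordinate $r$ around each $K$ so that the removed solid torus is
$\{r\leq0\}$ and $\{0\leq r\leq5\}$ is a collar of the corresponding
boundary torus of $N_0$. We also call its preimage in $W$ the collar of
$K$, and we write $T_K$ for the part of $W$ over the solid torus.

After an isotopy, the fibration is linear and independent of $r$ in the
collars. Choose a vector field $V$ covering a constant nonzero field on
the circle, which is also linear and independent of $r$ in the collars.
Then
\[ N_0=(F\times\R)/\bigl((x,z+\Lambda)\sim(\psi(x),z)\bigr),\qquad
V=\partial_z, \]
where $F$ is a compact connected surface with at least three boundary
circles and $\psi$ preserves $r$. The period $\Lambda$ can be prescribed
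by rescaling $V$. We lift $V$ to a field commuting with $Y$, which on
each collar is a generator of the $\T^3$-action. The lift extends over
$T_K$ as the same generator, and it is again called $V$.

Let $\T_K\subset\T^3$ be the two-torus which covers the rotations along
$\partial F$. It acts on $T_K$ and on the collar of $K$, commutes with $V$
and contains the circle generated by $Y$. It acts freely except on the
central torus of $T_K$. There its stabilizer is its intersection with the
meridian circle, which is a finite cyclic group by Lemma \ref{link}.

\section{Cut systems and walls}

Divide the components of the link into two nonempty families, said to be
of types 1 and 2. Put
$F_0=F\setminus\{r<5\}$, and let
$\partial F_0=\partial_1\sqcup\partial_2$ be the corresponding
$\psi$-invariant partition.

\begin{df}
A cut system of type 1 is a finite family of disjoint proper arcs in
$F_0$, with endpoints on $\partial_2$, which cuts $F_0$ into annuli each
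containing exactly one component of $\partial_1$. Cut systems of type 2
are defined by exchanging the indices.
\end{df}

The surface $F_0$ is obtained from a collar of $\partial_1$ by attaching
one-handles, and their cocores form a cut system of type 1.

Let $C$ be any such system. Since $F_0$ is connected and is not an
annulus, each of the annuli borders on some arc. For each arc of $C$, join
the two copies of its midpoint to $\partial_1$ by radial segments in the
annuli. The two segments form an arc with endpoints on $\partial_1$, and
these arcs make up the dual system $C^*$. The union $C\cup C^*$ cuts $F_0$
into hexagons, each having one side on $\partial_1$ and one on
$\partial_2$. Regluing the hexagons along $C$ produces a collar of each
component of $\partial_2$. Thus $C^*$ is a cut system of type 2.

\begin{lem}\label{chain}
Any two cut systems of type 1 are joined by a finite sequence of such
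systems in which consecutive members are disjoint.
\end{lem}
\begin{proof}
Call them $C$ and $C'$. After passing to a parallel copy of $C$, we may
assume that they are transverse and have no common endpoint. If they
intersect, we find a cut system disjoint from $C$ which meets $C'$ in
fewer points. The lemma then follows by induction.

Follow an arc of $C'$ which meets $C$, from an endpoint to its first point
on $C$, say on the arc $e$. This segment lies in one of the annuli $Q$ of
$C$, and its ends lie on the same boundary circle of $Q$. A neighborhood
in $Q$ of the union of the segment and the adjacent copy of $e$ is a
hexagon. Its complement consists of a disc and an annulus, separated from
the hexagon by arcs $e'$ and $e''$ respectively. If the second copy of $e$
lies on this disc, replace $e$ by $e'$. Otherwise replace $e$ by $e''$.
In either case the disc and the hexagon are glued into a disc, which is
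attached to an annulus along one side. So we obtain a cut system. It has
fewer intersections with $C'$, and a parallel copy of it misses $C$.
\end{proof}

Fix such a sequence $C_0,C_1,\dots,C_n=\psi^{-1}(C_0)$. By inserting
parallel copies we may assume that $n$ is even and positive. Extend the
arcs radially over the collars in which they end, and put $\Lambda=60n$.
For $0\leq i<n$ set
\[ D_{3i}=C_i,\qquad D_{3i+1}=C_i^*,\qquad D_{3i+2}=C_i. \]
We construct a \emph{wall} from $D_j$ near the level $z=20j$.

Remove from $F$ the parts $\{r<4\}$ of the collars in which the arcs of
$D_j$ end, and cut along $D_j$. Enlarge each resulting annulus slightly
across the cuts, so that there is an overlap on a thin strip about each
arc. Round the corners within $4\leq r<5$. We do this so that each piece
over a truncated collar has the form $\{r\geq u(\theta)\}$, where the
coordinate $\theta$ along $\partial F$ runs through a closed interval and
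$u=4$ except very near the arcs. We obtain immersions
\[ \iota:S^1\times[0,6]\to F, \]
one for each boundary circle of the same type as $D_j$. The second
coordinate is called $q$. We arrange that, for $q\leq5$, $\iota$ is the
standard parametrization of the collar of that circle, with $q=r$.

Choose a function $h$ on these annuli with $\lvert h\rvert\leq3$ and
$h=0$ for $q\leq5$, which equals $3$ near one copy of each strip and $-3$
near the other. Then $x\mapsto(\iota(x),20j+h(x))$ embeds the annuli
disjointly in $N_0$, transversely to $V$. Their images are the
\emph{sheets} of the $j$-th wall. A sheet \emph{belongs to} the component
$K$ from whose collar it issues. Note that every wall covers all of $F_0$.

Delete all sheets from an orbit of $V$ in $N_0\setminus\{r<2\}$. The
remaining components are bounded open segments, which we call
\emph{windows}. A one-parameter family of windows is continuous if their
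initial points and their lengths vary continuously.

\begin{lem}\label{windows}
Let $\cW$ be a set of windows with the following properties.
\begin{enumerate}
\item Every window with $r=2$ belongs to $\cW$.
\item If one member of a continuous family belongs to $\cW$, all do.
\item If a point of a window $w$ is a limit of points of windows in $\cW$,
then $w\in\cW$.
\end{enumerate}
Then $\cW$ contains all windows.
\end{lem}
\begin{proof}
Take a window in a collar and decrease $r$, keeping $\theta$ fixed. By the
shape of the sheets, no sheet ever enters the window. The window varies
continuously until one of its ends reaches the edge of a sheet, and at
that moment it lies in a limit of longer windows with smaller $r$. After
finitely many such events we reach $r=2$. Reading this backwards, we see
that the window belongs to $\cW$.

A window over $F_0$ lies either between the two copies of a strip or
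between two consecutive walls. In the first case it can be moved along the
strip to a collar. Windows of the second kind are parametrized by points
$x\in F_0$. The lower end lies on the highest sheet of the lower wall over
$x$, so it varies continuously except across one side of each strip of
that wall. The corresponding statement holds for the upper end. Thus the
windows vary continuously off parallel copies of two consecutive systems.
These systems are disjoint or dual, and in both cases every component of
the complement reaches $\partial F_0$. By (2), all windows over this
complement belong to $\cW$, and (3) gives the remaining ones.
\end{proof}

\section{Model vector fields}

Extend each sheet by a very thin band, parametrized by $6\leq q\leq7$. If
the sheet belongs to $K$, the circle bundle over it can be identified with
$\T_K\times[0,7]$, compatibly with the action on the collar of $K$ and with
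$Y$. Flowing along $V$, we obtain a \emph{box}
\[ \T_K\times[0,7)\times(-2,2)\subset W \]
with coordinates $(\theta,q,t)$, in which $V=\partial_t$ and the sheet lies
at $t=0$. The closures of the boxes are disjoint, and a box meets collars
other than that of $K$ only where $r>3$. Let $P_K$ be the union of $T_K$,
the part $r<2$ of the collar of $K$, and the boxes belonging to $K$. The
open sets $P_K$ are disjoint, and $\T_K$ acts on $P_K$, commuting with
$V$. Put $P=\bigcup P_K$. An invariant function on $P$ is called even
(resp.\ odd) if it is even (resp.\ odd) in $t$ on the part $q\geq3$ of
each box.

Pair the walls of type 1 as $(3i,3i+2)$, and those of type 2 as
$(6i+1,6i+4)$. The two walls of a pair are consecutive among the walls of
their type. The sets $\{q\leq6,\ t=\pm1\}$ in a box are its two
\emph{layers}. The one on the side of the partner wall is called inner,
and the other one outer. We define disjoint compact connected sets, called
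\emph{zones}, of two kinds.
\begin{itemize}
\item For each $K$, the zone $A_K$ is the union of $T_K$ and all outer
layers belonging to $K$.
\item For each pair of walls and each boundary circle of $F$ of their
type, there is a zone $B$. It consists of the parts $q\geq1$ of the two
inner layers issuing from that circle, together with the part of
$\{r=1\}$ between them.
\end{itemize}
The parts $q<1$ of the inner layers are discarded. The figure shows one
pair, modulo $\T_K$; the field $V$ points upwards.

\begin{center}
\begin{picture}(200,125)(0,-12)
\thicklines
\put(20,0){\line(0,1){110}}
\put(20,15){\line(1,0){150}}
\put(20,95){\line(1,0){150}}
\put(45,27){\line(0,1){56}}
\put(45,27){\line(1,0){125}}
\put(45,83){\line(1,0){125}}
\put(0,52){$T_K$}
\put(175,92){$A_K$}
\put(175,79){$B$}
\put(175,24){$B$}
\put(175,11){$A_K$}
\put(18,-11){$0$}
\put(43,-11){$1$}
\put(158,-11){$q=6$}
\end{picture}
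\end{center}

A point with $0<r\leq2$, not in a zone, is a \emph{petal point} of the zone
$Z$ if its $V$-orbit, in both directions, meets $Z$ before any other zone.
Modulo $\T_K$, this orbit segment is the right side of a rectangle whose
other three sides lie in $Z$ and which meets no other zone. The points
with $0<r\leq2$ which are neither petal points nor in a zone lie between
the two layers of a box and have $q\geq1$.

A \emph{face} is one side of the part $q\in J$ of a layer. Here $J=[1,6]$
for the side turned towards the other layer of the same box, and $J=[2,6]$
for the opposite side.

Put $\omega(u)=e^{-1/u^2}$. Fix a smooth function $a_0\geq0$ on $W$ with
the following properties. It equals $1$ outside a compact subset of $P$,
and it is invariant and even on $P$. It vanishes exactly on the zones and
is flat there. Next to a face at $t=t_*$, that is, for $q\in J$ and $t$
near $t_*$ on the side of the face, it equals $\omega(t-t_*)$. Such a
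function is obtained by a partition of unity from local ones. At the free
edge of a layer we use $\omega(t-t_*)+\omega((q-6)_+)$. Where a horizontal
and a vertical segment in the figure meet, we use $\omega(u)\omega(v)$ in
each right angle $\{u,v\geq0\}$, and at a corner of $B$ we use
$\omega(u_-)+\omega(v_-)$ outside that angle. Here $u_\pm$ are the
positive and negative parts of $u$.

\begin{df}
A \emph{model} is a vector field $X=aV+b$ on $W$ such that:
\begin{enumerate}
\item Outside a compact subset of $P$, $a$ is a positive constant and
$b=Y$.
\item On $P_K$, $a$ is an invariant function, and $b$ is an invariant
function with values in the Lie algebra $\R^2$ of $\T_K$. Moreover $a$ is
even and $b-Y$ is odd.
\item $a$ is positive outside the zones. Near each zone, $a$ is a positive
constant multiple of $a_0$, and $b$ is a nonzero constant.
\end{enumerate}
The set of models is denoted by $\cX$.
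\end{df}

The fields $\lambda a_0V+Y$ with $\lambda>0$ are models. In particular
$Y$ is a limit of models.

A path $y_s$ ($0\leq s\leq1$) is a \emph{slide} for $X$ if there are two
faces such that every orbit through the path converges backwards to the
first and forwards to the second, and the times at which it reaches a
given small distance from these faces are continuous in $s$.

\begin{lem}\label{models}
Let $X$ be a model.
\begin{enumerate}
\item Let $y\in W\setminus P$ lie over a window $w$. The part of the
$X$-orbit of $y$ outside $P$ projects onto the part of $w$ outside the
image of $P$.
\item A path in $W\setminus P$ over a continuous family of windows is a
slide. So is a path in the part $\{1\leq q\leq6,\ t=0\}$ of a box.
\item Every forward orbit of $X$ converges to a zone.
\end{enumerate}
\end{lem}
\begin{proof}
In a box, $q$ is constant along orbits and $t$ increases off the zones.
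An orbit entering a box with $q>6$ crosses it, and is translated in the
torus direction by
\[ \int_{-2}^2\frac{b(q,t)}{a(q,t)}\,dt
=\Bigl(\int_{-2}^2\frac{dt}{a(q,t)}\Bigr)Y. \]
Hence its projection to $N$ leaves the box at the same point as the orbit
of $V$. An orbit entering with $2\leq q\leq6$ converges to a face. This
gives (1) and the first part of (2), and the second part is immediate. An
orbit which stays in $P$ and is not in a zone projects to a vertical
segment in the figure, and converges to the upper end of it. This gives
(3).
\end{proof}

\section{Perturbation of holonomy}

In this section we show that the orbits in a slide can be exchanged by
conjugations which change a model very little.

\begin{lem}\label{generate}
Let $\Omega$ be an open interval and let $g$ be the time-one map of a
compactly supported vector field on $\T^2\times\Omega$. Then $g$ is a limit
of finite products of time-one maps of vector fields, supported in a fixed
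compact set, each of which is independent of $\theta_1$ or of $\theta_2$.
\end{lem}
\begin{proof}
Choose compact intervals $\Omega_1,\Omega_2\subset\Omega$ such that the
generator of $g$ is supported over $\Omega_1$ and $\Omega_1$ lies in the
interior of $\Omega_2$. Let $G$ be the closure of the group generated by
the flows of the fields in question which are supported over $\Omega_2$.
By the product formulas for the flow of a sum and of a bracket, the fields
whose flows lie in $G$ form a closed Lie algebra (compare \cite{BGH}).

Let $\partial$ be one of $\partial_{\theta_1},\partial_{\theta_2},
\partial_q$. Let $p=p(\theta_1,q)$ be supported over $\Omega_1$, let
$h=h(\theta_2)$, and let $\kappa(q)$ be supported in $\Omega_2$ and equal
to $1$ near $\Omega_1$. The Lie algebra contains
\[ [p\,\partial_q,\ hq\kappa\,\partial]-[qp\,\partial_q,\ h\kappa\,\partial]
=ph\,\partial+ph\,(\partial q)\,\partial_q, \]
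which is $ph\,\partial$ or $2ph\,\partial$. By Fourier expansion in
$\theta_2$, it contains the generator of $g$.
\end{proof}

\begin{lem}\label{cutoff}
Let $\beta\in\R^2\setminus\{0\}$, and for $\eta>0$ let
$X_\eta=a_\eta(t)\partial_t+\beta$ on $\T^2\times\Omega\times[t_0,t_1]$,
where $a_\eta>0$. Suppose that $a_\eta$ is independent of $\eta$ near $t_0$
and equals $\eta$ on a fixed compact interval $I\subset(t_0,t_1)$ of
positive length. Let $g$ be as in Lemma \ref{generate}, and let $k$ and
$\varepsilon>0$ be given. For every small $\eta$ there is a diffeomorphism
$\sigma$ of $\T^2\times\Omega\times[t_0,t_1]$ such that:
\begin{enumerate}
\item $\sigma$ is the identity near $t=t_1$, and also for $q$ outside a
compact subset of $\Omega$.
\item Near $t=t_0$, $\sigma$ preserves $t$ and $X_\eta$, and it equals $g$
on $t=t_0$.
\item $\lVert\sigma_*X_\eta-X_\eta\rVert_k<\varepsilon$.
\end{enumerate}
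\end{lem}
\begin{proof}
Choose a relatively compact open interval $\Omega_0\subset\Omega$ over
which the generator of $g$ is supported, and a compactly supported
function $\kappa(q)$ equal to $1$ near $\overline{\Omega}_0$. Divide $I$
into halves $I'$ and $I'+\ell$. Fix functions $\chi_1,\chi_2$ with disjoint
supports in the interior of $I'$, equal to $1$ on open intervals
$H_1,H_2$. Using adjacent Farey fractions, choose $\beta_1,\beta_2$ near
$\beta$ which are multiples of the two members of a basis of $\Z^2$.
Define
\[ b'(q,t)=\beta+\kappa(q)\sum_{i=1}^2
\bigl(\chi_i(t)-\chi_i(t-\ell)\bigr)(\beta_i-\beta). \]
We take $\beta_1,\beta_2$ so near $\beta$ that
$\lVert b'-\beta\rVert_k<\varepsilon/2$.

By Lemma \ref{generate}, applied in this basis, we can write
\[ g^{-1}=\exp(v_m)\circ\dots\circ\exp(v_1)\circ e. \]
Here everything is supported over $\Omega_0$, the field $v_j$ commutes
with $\beta_{i(j)}$ for some $i(j)\in\{1,2\}$, and $e$ is as near the
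identity as we please.

We now fold the strip $\Omega_0\times I'$. Squeeze it horizontally, and
bend the resulting thin strip into a zigzag with vertical straight parts,
whose turns lie in $\Omega\times H_1$ and $\Omega\times H_2$. This gives a
diffeomorphism $\Phi$, compactly supported in the interior of
$\{\kappa=1\}\times I'$, with two properties. First, each
$\Phi(\Omega_0\times\{t\})$ either is horizontal or lies in one of the sets
$\Omega\times H_i$. Second, if there are enough turns, there are successive
intervals $I_1<\dots<I_m$ in $I'$ with
$\Phi(\Omega_0\times I_j)\subset\Omega\times H_{i(j)}$. Let $\Phi$ act on
$\Omega\times(I'+\ell)$ by the translate of this map, as the identity
elsewhere, and trivially on $\T^2$. Put $b''=b'\circ\Phi$. For
$q\in\Omega_0$, $b''$ depends on $t$ only, and it equals $\beta_{i(j)}$ on
$I_j$. For all $q$ and all $t\in I'$ we have
$b''(q,t)+b''(q,t+\ell)=2\beta$. Therefore the functions
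\[ \gamma(q,t)=\int_{t_0}^t\frac{b''(q,u)}{a_\eta(u)}\,du,\qquad
\gamma_0(t)=\int_{t_0}^t\frac{\beta}{a_\eta(u)}\,du \]
agree near $t=t_0$ and near $t=t_1$. Over $\Omega_0$ we write
$\gamma=\gamma(t)$.

Let $I_0=[t_0,t_0']$ be a fixed interval, below $I$, on which $a_\eta$ is
independent of $\eta$. Define an isotopy $G_t$ from $\id$ to $g^{-1}$,
stationary near the endpoints, by specifying its generator $w_t$. On $I_0$
it generates a small isotopy from $\id$ to $e$, obtained by linear
interpolation. On $I_j$ it is $v_j$ times a bump function of integral
one, and elsewhere it is zero. Set
\[ \sigma_1(x,t)=\bigl(R_{\gamma(\cdot,t)}G_t\,g\,R_{-\gamma_0(t)}(x),\ t\bigr),
\qquad \sigma=\Phi\circ\sigma_1. \]
Then (1) and (2) hold, and differentiation gives
\[ \sigma_{1*}X_\eta=a_\eta\partial_t+b''+a_\eta\,R_{\gamma(t)*}w_t. \]

On $I_0$ the last term is independent of $\eta$, and it is smaller than
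$\varepsilon$ if $e$ was chosen near enough to the identity. On $I_j$ the
derivative of $\gamma$ is parallel to $\beta_{i(j)}$, so
$R_{\gamma(t)*}v_j$ is a translate of $v_j$ which does not depend on $t$.
Hence the last term has $C^k$ norm $O(\eta)$ on $I$. Since $\Phi$ does not
depend on $\eta$ and carries $b''$ to $b'$, on $I$ we get
\[ \sigma_*X_\eta-X_\eta=b'-\beta+O(\eta). \]
This proves (3).
\end{proof}

\begin{prop}\label{slide}
Let $y_s$ be a slide for $X\in\cX$. There is a compact segment $\Sigma$ of
the orbit of $y_1$ such that $X$ is a limit of fields $c\sigma_*X'$, where
$X'\in\cX$, $c>0$, the diffeomorphism $\sigma$ fixes the zones pointwise,
and $\sigma(y_0)\in\Sigma$.
\end{prop}
\begin{proof}
Next to each face put $u=\lvert t-t_*\rvert$. Choose $0<d<1/3$ so that, for
every face, the region $\{q\in J,\ 0\leq u\leq3d\}$ misses the path, $a$
is a multiple $a_1(u)$ of $\omega(u)$ on it, and $b$ is constant near it.
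Let $\Sigma_s$ be the orbit segment through $y_s$ between the levels $u=d$
of the two faces of the slide, and put $\Sigma=\Sigma_1$. The union of the
$\Sigma_s$ is compact. Each of them meets the regions above only in its two
end portions, since an orbit meeting such a region converges to its face.

We first slow down the field next to the faces. Let $J_\delta$ be the open
$\delta$-neighborhood of $J$. Choose cut-off functions with values in
$[0,1]$ and with $C^k$ norms $O(\delta^{-k})$, as follows: $\kappa(q)$ is
$1$ on $J_\delta$ and is supported in $J_{2\delta}$; $\kappa'(u)$ is $1$ on
$[\delta,2d]$ and is supported in $(\delta/2,3d)$; $\kappa''(u)$ is $1$ on
$[2\delta,3\delta]$ and is supported in $(\delta,4\delta)$. For $q\geq3$
we use the same functions at all faces. Next to every face, replace $a$ by
\[ a_\eta=a+\kappa\kappa'(a_1-a)+\kappa\kappa''(\eta-a_1). \]
For $\eta>0$ this defines a model $X_\eta$. The function $a_1-a$ is flat on
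the region above, and $a_1$ is flat on the face. By Lemma \ref{flat},
$X_\eta$ is as near $X$ as we wish if first $\delta$ and then $\eta$ is
small. Fix such a $\delta$. We may assume that the $\Sigma_s$ are orbit
segments of $X_\eta$, that $X_\eta$ is independent of $\eta$ near them,
and that they meet the sets $\{q\in J_\delta,\ \delta\leq u\leq d\}$ only at
their endpoints.

The segments $\Sigma_s$ are pairwise disjoint or equal. Hence a small
connected open neighborhood $D$ of the set of their initial points, in the
level $u=d$, is the bottom of an embedded flow box $D\times[0,1]$ of
$X_\eta$ whose top lies in the level $u=d$ of the other face. We take the
box so thin that both ends lie over the intervals $J_\delta$ and that it
meets the sets just mentioned only in its ends. Near the ends we let the
second coordinate be a function of $u$.

Choose a compactly supported field on $D$ whose time-one map $g$ takes the
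initial point of $\Sigma_0$ to that of $\Sigma_1$. On the flow box put
$\sigma=g\times\id$. It preserves the oriented orbits, so there
$c\sigma_*X_\eta=X_\eta$ for a positive function $c$, which equals $1$ near
the boundary of the box. The maps induced on the two ends are independent
of $\eta$. By Lemma \ref{cutoff}, with time reversed at the bottom,
$\sigma$ extends over the two adjacent sets
$\{q\in J_\delta,\ \delta\leq u\leq d\}$ so that
$\sigma_*X_\eta-X_\eta$ is arbitrarily small there when $\eta$ is small.
Put $\sigma=\id$ elsewhere, and $c=1$ outside the flow box.
\end{proof}

\section{Perturbation of invariant tori}

Fix a model $X=aV+b$, a zone $Z\subset P_K$ and an integer $k\geq1$. We
describe a preliminary perturbation, arbitrarily small in the $C^k$ norm,
which is used in both propositions of this section.

There are odd functions $\chi$ with $\lvert\chi\rvert\leq1$, supported in
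any given neighborhood of the zones in $P_K$, which equal $1$ near $A_K$
and $-1$ near the other zones in $P_K$. Add to $b$ the product of such a
function with a small constant vector. In this way we may assume that the
value $\beta$ of $b$ near $Z$ is rational, and that the circle
$\Gamma\subset\T_K$ generated by $\beta$ acts freely on $P_K$. Indeed, in
suitable coordinates the stabilizer of the central torus is generated by
$(1/m,0)$. It meets the circle with primitive direction $(m_1,m_2)$
trivially when $m_2$ is prime to $m$, and such directions are dense. Now
choose coordinates $(\theta_1,\theta_2)$ on $\T_K$ in which
$\beta=\beta_1\partial_{\theta_1}$, with $\beta_1\in\R\setminus\{0\}$.

Let $\nu:W\to[0,1]$ be invariant and even, equal to $0$ near the zones in
$P_K$, and equal to $1$ outside a thin neighborhood of them on which $b$
is locally constant. By Lemma \ref{flat} we can make
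$\lVert(1-\nu^{k+1})a\rVert_k$ arbitrarily small. Let $O$ be the component
containing $Z$ of the interior of $\nu^{-1}(0)$. Take a new $\chi$ as
above, supported in $\nu^{-1}(0)$. For a constant $\mu>0$, put
\[ \rho_\eta=\eta+(1-\eta)\nu^{k+1},\qquad
X_\eta=\rho_\eta aV+b+\eta\mu\chi\,\partial_{\theta_2}. \]
For small $\eta>0$ this is a model. As $\eta\to0$ it converges to $X_0$,
which is $C^k$-close to $X$ and equals $\beta$ on $O$.

The first proposition is the argument of \cite{FH}, localized to a zone.

\begin{prop}\label{spread}
Let $U$ be an open set meeting $Z$. Then $X$ is a limit of fields
$\sigma_*X'$, where $X'\in\cX$, $\sigma$ fixes the other zones pointwise,
and $Z\subset(\sigma^{-1}U)_{X'}$.
\end{prop}
\begin{proof}
The circle $\T_K/\Gamma$ acts without fixed points on the connected
three-manifold $O/\Gamma$. Finitely many closed discs transverse to this
action meet all orbits in $Z/\Gamma$. We may assume that they are disjoint.
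To arrange this, treat them one at a time: cover the next disc by small
discs in a slightly larger transversal, and move these by distinct small
rotations so that they miss the earlier discs. This is possible because an
orbit meets the earlier discs in a finite set.

A compactly supported isotopy of $O/\Gamma$ carries all these discs into
the image of $U\cap O$. Lift it to a $\Gamma$-equivariant isotopy of $O$,
and let $\sigma$ be its final map, extended by the identity. Then
$\sigma^{-1}U$ meets every $\T_K$-orbit in $Z$. Since $\sigma_*X_0=X_0$, we
have $\sigma_*X_\eta\to X_0$. Take $X'=X_\eta$ with $\eta$ small and
$\eta\mu/\beta_1$ irrational. Each $\T_K$-orbit in $Z$ is then a minimal
set of $X'$, and so it lies in $(\sigma^{-1}U)_{X'}$.
\end{proof}

The second proposition moves a point of the zone to a point far from it.

\begin{prop}\label{push}
Let $y$ be a petal point of $Z$. Then $X$ is a limit of fields
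$c\sigma_*X'$, where $X'\in\cX$, $c>0$, $\sigma$ fixes the other zones
pointwise, and $y\in\sigma(Z)$.
\end{prop}
\begin{proof}
Over a neighborhood of the rectangle determined by $y$ we have coordinates
$(\theta_1,\theta_2,r,z)$ with $V=\partial_z$. We choose $\nu$ so that,
near this rectangle, it differs from $1$ only close to $Z$. Writing
$b=(b_1,b_2)$, we have there
\[ X_\eta=b_1\partial_{\theta_1}+\rho_\eta\zeta,\qquad
\zeta=a\,\partial_z+(b_2+\mu\chi)\,\partial_{\theta_2}, \]
because $b=(\beta_1,0)$ wherever $\nu\neq1$. We regard $\zeta$ as a field
on the quotient by $\Gamma$. It does not depend on $\eta$.

In this quotient, join the image of $y$ to the left side of the rectangle
by a segment $e$ along which only $r$ varies. Its left endpoint lies in
$Z/\Gamma$. The function $r$ is constant along the orbits of $\zeta$. The
orbits through points of $e$ near the left endpoint remain in $O/\Gamma$.
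Along the orbits through the rest of $e$, the coordinate $z$ tends
uniformly to the top and bottom of the rectangle. So there is $T>0$,
independent of $\mu$, such that all orbits through $e$ lie in $O/\Gamma$ at
all times $\lvert\tau\rvert\geq T$.

Take $\mu<1/(20T)$. The orbit through the left endpoint has period
$1/\mu>20T$, and $z$ is strictly monotone on the other orbits through $e$.
Hence the flow embeds $e\times[-10T,10T]$. Thickening $e$ to a small open
transverse disc $D$, we obtain a flow box $D\times[-10T,10T]$ with
coordinates $(x,\tau)$, in which $\zeta=\partial_\tau$, and whose part
$\lvert\tau\rvert\geq T$ lies in $O/\Gamma$.

Let $g_\tau$ be a compactly supported isotopy of $D$ which is the identity
for $\lvert\tau\rvert\geq2T$, and which for $\lvert\tau\rvert\leq T$ is a
fixed map $g$ taking the left endpoint of $e$ to the right one. Put
$\bar\sigma(x,\tau)=(g_\tau(x),\tau)$. The orbits of
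$\bar\sigma_*\partial_\tau$ go where we want, and it remains to correct the
amount by which their lifts turn in the $\theta_1$ direction.

Define
\[ h_\eta(x)=\frac1{\beta_1}\int_{-T}^T\frac{\eta\,b_1}{\rho_\eta}(x,\tau)\,d\tau,
\qquad w_\eta=h_\eta-h_\eta\circ g. \]
The function $w_\eta$ has compact support in $D$. For small $\eta$ we have
$\lvert\eta b_1/\rho_\eta\rvert\leq\lvert\beta_1\rvert$, and so
$\lvert w_\eta\rvert\leq4T$. Choose a function $\phi(\tau)$ of integral
one, supported in $(2T,10T)$, with $0\leq\phi\leq1/(6T)$. Then
$\lvert w_\eta\phi\rvert\leq2/3$. Over the flow box put
\[ \rho'=\frac{\rho_\eta}{1+w_\eta\phi},\qquad
\widetilde X=b_1\partial_{\theta_1}+\rho'\,\bar\sigma_*\partial_\tau, \]
and put $\widetilde X=X_\eta$ elsewhere.

For every $x\in D$, both $(b_1/\rho')\circ\bar\sigma$ and $b_1/\rho_\eta$
have integral $\beta_1(18T+h_\eta(x))/\eta$ over
$\{x\}\times[-10T,10T]$. Therefore
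\[ v(x,\tau)=\int_{-10T}^\tau
\Bigl(\frac{b_1}{\rho'}\circ\bar\sigma-\frac{b_1}{\rho_\eta}\Bigr)
(x,\tau')\,d\tau' \]
has compact support in the interior of the box. The map
\[ \sigma(\theta_1,x,\tau)=\bigl(\theta_1+v(x,\tau),\ \bar\sigma(x,\tau)\bigr) \]
extends by the identity, and over the box it carries $X_\eta/\rho_\eta$ to
$\widetilde X/\rho'$. Thus $\widetilde X=c\sigma_*X_\eta$ with $c>0$.
Moreover $\sigma$ takes a $\Gamma$-orbit in $Z$ onto the $\Gamma$-orbit of
$y$, and the box meets no other zone.

The difference $\widetilde X-X_\eta$ is supported where
$\lvert\tau\rvert\geq T$, and there it equals
\[ \eta\bigl((1+w_\eta\phi)^{-1}\bar\sigma_*\partial_\tau-\partial_\tau\bigr). \]
To estimate it, note that
\[ \frac{\eta}{\rho_\eta}
=\Psi\Bigl(\bigl((1-\eta)/\eta\bigr)^{1/(k+1)}\nu\Bigr),\qquad
\Psi(s)=\frac1{1+s^{k+1}}, \]
and that each derivative of $\Psi$ is bounded on $[0,\infty)$. So the
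derivatives of order $j$ of $\eta/\rho_\eta$ are $O(\eta^{-j/(k+1)})$. The
same bounds follow for $w_\eta$ and for $(1+w_\eta\phi)^{-1}$. Hence
$\lVert\widetilde X-X_\eta\rVert_k=O(\eta^{1/(k+1)})$, and we take
$X'=X_\eta$ with $\eta$ small.
\end{proof}

\section{Minimality}

Let $\mathcal O$ be the set of all fields $c\sigma_*X$, where $X\in\cX$,
$\sigma$ is a diffeomorphism of $W$ and $c$ is a positive function.

\begin{df}
A pair $(X,U)$ consisting of a model and an open set is \emph{good} if $X$
is a limit of fields in $\mathcal O$ all of whose orbits meet $U$. A compact
set $E\subset W$ is \emph{absorbing} if $(X,U)$ is good for every model $X$
and every open set $U$ with $E\subset U_X$.
\end{df}

By Lemma \ref{models} (3), the union of all zones is absorbing. Our aim is
to show that every pair with $U\neq\emptyset$ is good.

We use two observations. First, if $X$ is a limit of fields $c\sigma_*X'$
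for which $(X',\sigma^{-1}U)$ is good, then $(X,U)$ is good. This is because,
for fixed $c$ and $\sigma$, the operation $c\sigma_*$ is continuous and
preserves $\mathcal O$. Second, if $E\subset U_X$ is compact and
$c\sigma_*X'$ is near enough to $X$, then
$\sigma^{-1}E\subset(\sigma^{-1}U)_{X'}$ by \eqref{sat}.

For a union $E$ of zones, possibly empty, let $\cA(E)$ be the set of points
$y$ such that $E\cup\{y\}$ is absorbing. Let $\cW(E)$ be the set of windows
$w$ such that all points of $W\setminus P$ over $w$ lie in $\cA(E)$.

\begin{lem}\label{rules}
The following hold.
\begin{enumerate}
\item $\cA(E)$ is closed.
\item If a path is a slide for every model and starts in $\cA(E)$, then it
ends in $\cA(E)$.
\item If $Z$ is a zone and $E\cup Z$ is absorbing, then $\cA(E)$ contains
$Z$ and all petal points of $Z$.
\item $\cW(E)$ has properties (2) and (3) of Lemma \ref{windows}.
\end{enumerate}
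\end{lem}
\begin{proof}
(1) holds because $U_X$ is open.

(2) Let $y_0\in\cA(E)$ and suppose that $E\cup\{y_1\}\subset U_X$. With
the notation of Proposition \ref{slide}, $E\cup\Sigma\subset U_X$. Close
approximants therefore satisfy $E\cup\{y_0\}\subset(\sigma^{-1}U)_{X'}$.
So $(X',\sigma^{-1}U)$ is good, and hence so is $(X,U)$.

(3) We may assume that $Z$ is not contained in $E$. Let $y\in Z$ and
$E\cup\{y\}\subset U_X$. Apply Proposition \ref{spread} to a neighborhood
of $y$ whose closure lies in $U_X$. Close approximants satisfy
$E\cup Z\subset(\sigma^{-1}U)_{X'}$, so $(X,U)$ is good. Thus
$Z\subset\cA(E)$. Next let $y$ be a petal point with
$E\cup\{y\}\subset U_X$. For close approximants in Proposition \ref{push},
$(\sigma^{-1}U)_{X'}$ contains $E$ and a point of $Z$. By the case just
proved, $(X,U)$ is good.

(4) By Lemma \ref{models} (1), a window belongs to $\cW(E)$ as soon as
$\cA(E)$ contains one circle of $W\setminus P$ over it. A continuous family
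of windows lifts to a path in $W\setminus P$ through any point of such a
circle, so the first property follows from (2) and Lemma \ref{models} (2).
If one point of a window is a limit of points of windows in $\cW(E)$, then
so is each of its points. Taking a point outside the images of the closed
boxes and using (1), we obtain the second property.
\end{proof}

\begin{lem}\label{onezone}
Every zone is absorbing.
\end{lem}
\begin{proof}
Write $Z\to Z'$ if, for every union $E$ of zones, $E\cup Z'$ is absorbing
whenever $E\cup Z$ is. This relation is transitive. It is enough to prove
that it holds for all pairs of zones, since we can then replace the zones
in their union, one after another, by any given one.

Let $B\subset P_K$ be a zone of the second kind. Every neighborhood of $B$
contains petal points of $A_K$, with $r$ slightly less than $1$. By
Lemma \ref{rules} (3), $A_K\to B$.

The zone $B$ is associated with a pair of walls and a boundary circle of
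$F$. Between the two walls there is a wall of the other type. Let $S$ be
any sheet of that wall which enters the collar of this circle, and suppose
that $S$ belongs to $K'$. We claim that $B\to A_{K'}$. Choose $\theta$ so
that $S$ has its edge over $(\theta,4)$. The windows between the pair over
$(\theta,r)$, for $2\leq r<4$, form a continuous family, and at $r=2$ the
points of $W\setminus P$ over the window are petal points of $B$. If
$E\cup B$ is absorbing, all these windows belong to $\cW(E)$. As $r\to4$,
the corresponding orbits of any model $X$ cross the box of $S$ at values of
$q$ tending to $6$. They therefore come arbitrarily near $A_{K'}$. So if
$E\cup A_{K'}\subset U_X$, then $U_X$ contains a point of $\cA(E)$, and
$(X,U)$ is good. This proves the claim.

It remains to connect the zones $A_K$. A hexagon of $C_0\cup C_0^*$ has
two sides on $\partial F_0$, which determine a component $K$ of type 1 and
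a component $K'$ of type 2. The sheet of wall 1 containing this hexagon
belongs to $K'$, and it enters the collar of $K$ between the pair $(0,2)$.
The sheet of wall 2 containing it belongs to $K$, and it enters the collar
of $K'$ between the pair $(1,4)$. Hence $A_K\to A_{K'}$ and
$A_{K'}\to A_K$. Adjacent hexagons have $K$ or $K'$ in common, and every
component of the link occurs. Since $F_0$ is connected, the proof is
complete.
\end{proof}

\begin{prop}\label{good}
Every pair $(X,U)$ with $X\in\cX$ and $U\neq\emptyset$ is good.
\end{prop}
\begin{proof}
By Lemmas \ref{onezone} and \ref{rules}, $\cA(\emptyset)$ contains all
zones and all petal points. In particular $\cW(\emptyset)$ contains the
windows with $r=2$. By Lemma \ref{windows} it contains all windows, that
is, $W\setminus P\subset\cA(\emptyset)$. In a box, the points with $q=1$ and
$t=0$ are limits of petal points. Sliding in the $q$ direction, we see
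that $\cA(\emptyset)$ contains $\{1\leq q\leq6,\ t=0\}$. Every orbit of $X$
meets one of the sets just listed. Hence $U_X$ contains a point of
$\cA(\emptyset)$.
\end{proof}

\begin{thm}\label{main}
Let $M$ be a closed connected three-manifold and let $f$ be a
diffeomorphism of $M$ of finite order. Suppose that $\langle f\rangle$ acts
freely, or that $M$ is orientable and $f$ preserves orientation. Then $f$
is a $C^\infty$ limit of minimal $C^\infty$ diffeomorphisms.

In particular, every closed connected three-manifold admits a minimal
$C^\infty$ diffeomorphism isotopic to the identity.
\end{thm}
\begin{proof}
The closure $\overline{\mathcal O}$ in the Fr\'echet space of vector fields
on $W$ is a Baire space, and it contains $Y$. For a nonempty open set $U$,
the fields all of whose orbits meet $U$ form an open subset of
$\overline{\mathcal O}$. This subset is dense: by Proposition \ref{good},
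applied to $(X,\sigma^{-1}U)$, its closure contains each
$c\sigma_*X\in\mathcal O$. Let $U$ run through a countable base. By
Baire's theorem, the fields all of whose orbits are dense form a dense
subset of $\overline{\mathcal O}$.

Take such a field near $Y$. It has $M\times\{0\}$ as a global cross
section, and its first return map is a diffeomorphism near $f$. Every orbit
of the flow is dense in $W$, and so every orbit of the return map is dense
in $M$. For the last assertion take $f=\id$, and note that nearby
diffeomorphisms are isotopic.
\end{proof}

\begin{cor}\label{hyperbolic}
Every orientation preserving diffeomorphism of a closed connected
orientable hyperbolic three-manifold is isotopic to a minimal $C^\infty$
diffeomorphism.
\end{cor}
\begin{proof}
By Gabai's theorem \cite{Ga}, every diffeomorphism of such a manifold is
isotopic to an isometry. The isometry group is finite, so
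Theorem \ref{main} applies.
\end{proof}

\section{Examples}

\begin{exm}
A three-manifold with a locally free circle action is a Seifert manifold.
Hence the theorem of \cite{FH} does not apply to a hyperbolic manifold, to
a connected sum of two or more copies of $S^2\times S^1$, or to a
connected sum of three lens spaces. By Theorem \ref{main}, each of these
carries minimal diffeomorphisms arbitrarily near the identity.
\end{exm}

\begin{exm}
Some hypothesis on the periodic map is necessary in Theorem \ref{main}. A
reflection of $S^3$ has Lefschetz number $2$, so every map homotopic to it
has a fixed point. On the other hand, fixed points of $f$ are not in
themselves an obstruction. The theorem applies to the covering
transformations of any cyclic covering of $S^3$ branched over a knot, and
these fix a circle pointwise.
\end{exm}

\begin{exm}
Let $M$ be any closed connected three-manifold and let $\alpha$ be a
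minimal diffeomorphism isotopic to the identity. The crossed product
$C(M)\rtimes_\alpha\Z$ is simple, and it has finite nuclear dimension by
\cite{TW}. The mapping torus of $\alpha$ is $M\times S^1$, so Connes'
Thom isomorphism \cite{Co} gives
\[ K_i(C(M)\rtimes_\alpha\Z)\cong K^0(M)\oplus K^1(M),\qquad i=0,1. \]
For instance, both groups are $\Z^2$ when $M$ is a hyperbolic integral
homology sphere, just as for a minimal diffeomorphism of $S^3$.
\end{exm}

\end{document}
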